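\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\K}{\mathbb K}
\newcommand{\U}{\mathbb U}
\newcommand{\M}{\mathfrak M}
\newcommand{\CL}{\mathcal L}
\newcommand{\CC}{\mathcal C}
\newcommand{\CJ}{\mathcal J}
\newcommand{\Om}{\Omega}
\newcommand{\bO}{\partial\Omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\noindent Partial Differential Equations\smallskip

\title[Good measures for an arbitrary absorption]{The good measures of semilinear elliptic equations with an arbitrary absorption term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Om\subset\R^N$ be a bounded $C^2$ domain and $g$ any continuous nondecreasing function with $g(0)=0$. We determine all the measures $\mu$, in $\Om$ and on $\bO$, for which the Dirichlet problem for $-\Delta u+g(u)$ has a solution. The condition is an explicit Wiener type test, to be satisfied at $|\mu|$-almost every point. It also gives a formula for the reduced measure of Brezis, Marcus and Ponce, and it extends to the Hardy operators $-\Delta-\kappa d^{-2}$, $0<\kappa\le\frac14$, in convex domains of dimension $N\geq3$. For $g(u)=e^u-1$ and every $N\geq2$, a positive measure $\mu$ in $\Om$ is good if and only if its upper logarithmic average density of dimension $N-2$ is at most $4\pi$, $\mu$-almost everywhere.
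\end{abstract}
\maketitle

\begin{center}{\bf Les bonnes mesures des équations elliptiques semi-linéaires avec un terme d'absorption quelconque}\end{center}
\begin{quotation}
{\footnotesize{\sc Résumé.} Pour toute fonction $g$ continue, croissante et nulle en $0$, nous déterminons les mesures, intérieures ou portées par le bord, pour lesquelles le problème de Dirichlet associé à $-\Delta u+g(u)$ a une solution. Le critère est un test de type Wiener. Il fournit la mesure réduite et s'étend aux opérateurs de Hardy.}
\end{quotation}
\medskip

\noindent{\bf Version française abrégée.}
À une mesure positive $\mu$ sur $\overline\Om$ nous associons le potentiel tronqué $P_\mu(x,r)$ défini par \eqref{Pint} et \eqref{Pbd}, puis la borne supérieure $\tau_\mu(x)$ des $t\geq0$ pour lesquels l'intégrale \eqref{test} converge. Le problème \eqref{P} a une solution si et seulement si $\tau_\mu\geq1$ $\mu$-presque partout (Théorème 1). Dans tous les cas, la plus grande bonne mesure majorée par $\mu$ est $\min(1,\tau_\mu)\mu$ (Théorème 2). Pour $g(u)=e^u-1$, la condition en un point intérieur signifie que la densité moyenne \eqref{Theta} ne dépasse pas $4\pi$ (Théorème 3). L'outil principal est l'estimation \eqref{level} des ensembles de niveau des potentiels de Green et de Poisson.

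\begin{center}\rule{10cm}{0.4pt}\end{center}

Let $\Om\subset\R^N$, $N\geq2$, be a bounded $C^2$ domain, $d=\dist(\cdot,\bO)$, and
\[
\CL=-\Delta-\frac{\kappa}{d^2},\qquad 0\le\kappa\le\tfrac14,\qquad \alpha=\tfrac12\big(1+\sqrt{1-4\kappa}\big).
\]
The main case is the Laplacian, $\kappa=0$. When $\kappa>0$ we suppose that $N\geq3$ and that $\Om$ is convex. The first eigenvalue of $\CL$ is then positive, and its eigenfunction satisfies $\phi\asymp d^\alpha$. The Green and Poisson kernels obey
\begin{equation}\label{kernels}
G(y,z)\asymp \frac1{|y-z|^{N-2}}\min\Big\{1,\frac{d(y)^\alpha d(z)^\alpha}{|y-z|^{2\alpha}}\Big\},\qquad
K(y,z)\asymp\frac{d(y)^\alpha}{|y-z|^{N-2+2\alpha}},
\end{equation}
except that $G(y,z)\asymp\ln(1+d(y)d(z)|y-z|^{-2})$ if $N=2$. This is classical for $\kappa=0$; for $\kappa>0$ see \cite{FMT,GV1,GV2}.

For a measure $\mu$ on $\overline\Om$ put $\hat\mu=\phi\,\mu\lfloor_\Om+\mu\lfloor_{\bO}$. Let $\M$ be the space of signed measures with $\|\mu\|:=|\hat\mu|(\overline\Om)<\infty$, and $\M_+$ its positive cone. We write
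\[
\G[\mu]=\int_\Om G(\cdot,z)\,d\mu(z),\qquad \K[\mu]=\int_{\bO}K(\cdot,z)\,d\mu(z),\qquad \U[\mu]=\G[\mu]+\K[\mu],
\]
and denote the kernel of $\U$ by $U(y,z)$. Throughout, $g:\R\to\R$ is continuous and nondecreasing and $g(0)=0$. No convexity or growth condition is imposed. A solution of
\begin{equation}\label{P}
\CL u+g(u)=\mu\lfloor_\Om\quad\text{in }\Om,\qquad u=\mu\lfloor_{\bO}\quad\text{on }\bO
\end{equation}
is a function $u\in L^1_\phi:=L^1(\Om,\phi\,dy)$ such that $g(u)\in L^1_\phi$ and $u+\G[g(u)]=\U[\mu]$. This is the integral form of the usual weak formulation. As in \cite{BMP}, we call $\mu\in\M$ \emph{good} if a solution exists.

Every measure is good when $g$ is subcritical \cite{BB,GmV,GV1}. For supercritical powers, the good measures are those which do not charge the null sets of a Bessel or Besov capacity \cite{BaP,MV,GV1}. Exponential nonlinearities with interior data in the plane were treated by Vázquez \cite{Va}. For more general $g$ there are descriptions by decomposition or by approximation \cite{BMP,AM,Kl}. The problem of recognizing the good measures explicitly, raised for exponential nonlinearities by Brezis, Marcus and Ponce \cite{BMP}, has to our knowledge remained open, even for $e^u-1$ when $N\geq3$. In that case the condition $\mu\le4\pi\mathcal H^{N-2}$ is sufficient \cite{BLOP} but not necessary \cite{Po}. For boundary data, \cite{Ve} gives separate necessary and sufficient conditions in terms of Orlicz spaces.

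Our criterion involves a truncated potential of $\mu\in\M_+$. For $x\in\Om$ set
\begin{equation}\label{Pint}
P_\mu(x,r)=\frac1{|S^{N-1}|}\int_r^{d(x)/2}\frac{\mu(B_s(x))}{s^{N-1}}\,ds,
\end{equation}
with the value $0$ if $r\geq d(x)/2$. For $x\in\bO$ set, with $\sup\emptyset=0$,
\begin{equation}\label{Pbd}
P_\mu(x,r)=\sup\{\K[\mu](y):\ y\in\CC_x,\ |y-x|>r\}.
\end{equation}
If $\kappa=0$, $\CC_x$ is the inner normal segment $\{x+s\mathbf n_x:0<s<r_0\}$, where $r_0>0$ is fixed so that $d(x+s\mathbf n_x)=s$ for all $x\in\bO$ and $0<s\le r_0$. If $\kappa>0$, it is the cone $\{y\in\Om:d(y)>\delta_0|y-x|\}$, where $\delta_0=\delta_0(\Om,\kappa)\in(0,1)$ is fixed after \eqref{carleson} below. In all cases $P_\mu$ is Borel, nonincreasing in $r$ and nondecreasing in $\mu$.

Let $\ell(r)=\ln(e/r)$ if $N=2$ and $x\in\Om$, and $\ell(r)=1$ otherwise. We define
\begin{equation}\label{test}
\tau_\mu(x)=\tau^g_\mu(x)=\sup\Big\{t\geq0:\ \int_0^1\frac{g(tP_\mu(x,r))}{1+P_\mu(x,r)}\,r\ell(r)\,dr<\infty\Big\}\in[0,\infty].
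\end{equation}

\begin{theorem}
A measure $\mu\in\M_+$ is good if and only if $\tau_\mu\geq1$ $\mu$-a.e. More generally, let $\check g(s)=-g(-s)$. Then $\mu\in\M$ is good if and only if $\tau^g_{\mu^+}\geq1$ $\mu^+$-a.e.\ and $\tau^{\check g}_{\mu^-}\geq1$ $\mu^-$-a.e.
\end{theorem}

The \emph{reduced measure} $\mu^*$ of $\mu\in\M_+$ is the largest good measure below $\mu$. It was introduced for the Laplacian in \cite{BMP,BP}, where it appears as the datum that survives when $g$ is approximated by its truncations.

\begin{theorem}
For every $\mu\in\M_+$ the reduced measure exists and equals $\min\{1,\tau_\mu\}\,\mu$.
\end{theorem}

For exponential nonlinearities $\tau_\mu$ is a density. Let $\omega_k$ be the volume of the unit ball of $\R^k$, with $\omega_0=1$. For $x\in\Om$ put
\begin{equation}\label{Theta}
\Theta_\mu(x)=\limsup_{r\to0}\frac1{\ln(1/r)}\int_r^{d(x)/2}\frac{\mu(B_s(x))}{\omega_{N-2}\,s^{N-2}}\,\frac{ds}s.
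\end{equation}
This is the upper average, or order-two, density of Bedford and Fisher \cite{BF}.

\begin{theorem}
I- If $g(s)=e^{s^\beta}-1$ for $s\geq0$, with $\beta>0$, then for $\mu\in\M_+$ and $x\in\overline\Om$
\[
\frac1{\tau_\mu(x)}=\limsup_{r\to0}\frac{P_\mu(x,r)}{(2\ln(1/r))^{1/\beta}}.
\]
II- Let $\kappa=0$ and $g(s)=e^s-1$. Then $\mu\in\M$ is good if and only if
\begin{align*}
\Theta_{\mu^+}(x)&\le4\pi&&\text{for $\mu^+$-a.e. }x\in\Om,\\
\limsup_{r\to0}\frac{\K[\mu^+](x+r\mathbf n_x)}{\ln(1/r)}&\le2&&\text{for $\mu^+$-a.e. }x\in\bO.
\end{align*}
If $\mu\in\M_+$ is carried by $\Om$, then $\mu^*=\min\{1,4\pi/\Theta_\mu\}\,\mu$.
\end{theorem}

For $N=2$ we have $\Theta_\mu(x)=\mu(\{x\})$, and the interior condition is that of \cite{Va}. In higher dimension the averaging over scales matters. Let $\mu$ be $a$ times the occupation measure in $\Om\subset\R^4$ of a standard Brownian motion started in $\Om$. A two-sided path through $0$ spends a mean time $s^2$ in $B_s(0)$. The ergodic theorem for Brownian scaling, used as in \cite{FX}, gives almost surely $\Theta_\mu=a/\pi$ $\mu$-a.e. Thus $\mu$ is good for $e^u-1$ exactly when $a\le4\pi^2$, although the path has zero $\mathcal H^2$ measure.

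The method comes from the subcritical existence theorem of Gkikas and Véron \cite{GV1}, which follows the line of \cite{BB,GmV}. They deduce from \eqref{kernels} a bound for the weighted measure of the level sets $\{\U[\mu]>\lambda\}$ by a power of $\|\mu\|/\lambda$, and this controls $g(\U[\mu])$. We replace their bound by \eqref{level}, in which each point of $\mu$ contributes at its own scale. For powers, the integrated form of \eqref{level} is an inequality of Wolff's type \cite{HW}. The new feature is that the two levels in \eqref{level} differ by a factor arbitrarily close to $1$, which allows $g$ to be arbitrary. The converse uses the integral \eqref{fubini}, a variant of the one that defines the fine singular set of Dynkin and Kuznetsov \cite{DK}.
\medskip

\noindent{\it Proof of Theorem 1.} Let $\Gamma(s)=s^{2-N}/((N-2)|S^{N-1}|)$ if $N\geq3$, and $\Gamma(s)=\frac1{2\pi}\ln\frac{2+\diam\Om}s$ if $N=2$. Since $\kappa d^{-2}$ is locally bounded,
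\begin{equation}\label{diag}
G(y,z)/\Gamma(|y-z|)\to1\quad\text{as }|y-z|\to0,\ \text{locally uniformly in }\Om.
\end{equation}

\noindent{\it Step 1: two standard facts.} We claim that

(a) the good measures form a closed subset of $(\M,\|\cdot\|)$;

(b) if $m,m'\in\M_+$ and $g(\U[m]),\,\check g(\U[m'])\in L^1_\phi$, then $m-m'$ is good.

Let $v=\G[f]+\U[\mu]$ with $f\in L^1_\phi$ and $\mu\in\M$. By Kato's inequality, $v_+-\G[f\one_{\{v>0\}}]-\U[\mu^+]$ is $\CL$-subharmonic. It lies below the Green potential $2\G[|f|]$, so it is nonpositive:
\begin{equation}\label{kato}
v_+\le\G[f\one_{\{v>0\}}]+\U[\mu^+].
\end{equation}
For solutions $u_1,u_2$ with data $\mu_1,\mu_2$ this yields
\[
|u_1-u_2|+\G[|g(u_1)-g(u_2)|]\le\U[|\mu_1-\mu_2|].
\]
We have $\int_\Om\U[\sigma]\phi\,dy\asymp\|\sigma\|$ for $\sigma\in\M_+$, by \eqref{kernels} and because $\G[\phi]$ is a multiple of $\phi$. Hence $u$ and $g(u)$ are Lipschitz functions of the datum, with values in $L^1_\phi$. This proves (a).

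For (b) let $w=\U[m]$, $w'=\U[m']$ and $\tilde g(u)=g(\max\{-w',\min\{u,w\}\})$. Then $|\tilde g(u)|\le f_0:=g(w)+\check g(w')$. The set $\{\G[f]:|f|\le f_0\}$ is convex and compact in $L^1_\phi$: if $h_n\to h$ weakly-$*$ in $L^\infty$, then $\G[h_nf_0]\to\G[hf_0]$ a.e., with domination. By Schauder's theorem there is $u$ with $u=w-w'-\G[\tilde g(u)]$. Inequality \eqref{kato}, applied to $u-w$ and to $-u-w'$, gives $-w'\le u\le w$. So $\tilde g(u)=g(u)$, and (b) follows.
\medskip

\noindent{\it Step 2: properties of $P$.} In this step $x$ is fixed and omitted from the notation, and constants may depend on $x$ and on the measures. Let $\sigma\in\M_+$. If $x\in\Om$, Fubini's theorem gives
\begin{equation}\label{Pgamma}
P_\sigma(r)=\int\big(\Gamma(\max\{|x-z|,r\})-\Gamma(d(x)/2)\big)_+\,d\sigma(z).
\end{equation}
The mean of $\Gamma(|\cdot-z|)$ over $B_r(x)$ is at most $C\,\Gamma(\max\{|x-z|,r\})$. Therefore
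\begin{equation}\label{meanint}
\frac1{|B_r|}\int_{B_r(x)}\U[\sigma]\,dy\le C(1+P_\sigma(r)),\qquad r<d(x)/4.
\end{equation}
If $x\in\bO$, put
\[
Q_\sigma(r)=r^\alpha\!\int\frac{d\hat\sigma(z)}{(r+|z-x|)^{N-2+2\alpha}}
=(N-2+2\alpha)\,r^\alpha\!\int_0^\infty\frac{\hat\sigma(B_s(x))\,ds}{(r+s)^{N-1+2\alpha}}.
\]
Let $y\in\CC_x$, $r=|y-x|$ and $B=B_{d(y)/2}(y)$, so that $d(y)\asymp r$. Then
\begin{equation}\label{meanbd}
\frac1{|B|}\int_B\U[\sigma]\le CQ_\sigma(r),\qquad
\K[\sigma](y)\asymp Q_\sigma(r)\ \text{ if $\sigma$ is carried by }\bO.
\end{equation}
Indeed, if $|z-y|\geq\frac34d(y)$, then $|p-z|\asymp r+|z-x|$ for $p\in B$, and \eqref{kernels} applies. For the other points $z$ we have $\phi(z)\asymp r^\alpha$, and the mean of $G(\cdot,z)$ over $B$ is at most $Cr^{2-N}$.

Let $m\in\M_+$, carried by $\bO$ if $x\in\bO$, and suppose that $\hat\sigma(B_s(x))=o(m(B_s(x)))$ as $s\to0$. From \eqref{Pint}, the second formula for $Q$ and \eqref{meanbd}, we get for each $\ep>0$ and $0<r\le1$
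\begin{equation}\label{small}
P_\sigma(r)\le\ep P_m(r)+C_\ep,\qquad\text{and}\quad Q_\sigma(r)\le\ep Q_m(r)+C_\ep\ \text{ if }x\in\bO.
\end{equation}

Now let $P=P_\mu$ with any $\mu\in\M_+$. We have
\begin{equation}\label{doubling}
1+P(r/2)\le C(1+P(r)),\qquad0<r\le1.
\end{equation}
For $x\in\Om$ this holds because $P(r/2)-P(r)\le Cr^{2-N}\mu(B_r(x))\le CP(r)$ for small $r$. For $x\in\bO$ it follows from \eqref{meanbd}.

Put $r_j=2^{-j}$, $P_j=P(r_j)$, $\CJ=\{j\geq1:P_j>P_{j-1}\}$, and
\[
H(s)=\int_0^s\frac{dg(\lambda)}{1+\lambda}\ \geq\ \frac{g(s)}{1+s}.
\]
For each $t>0$, the following quantities are all finite or all infinite:
\begin{equation}\label{three}
\int_0^1\frac{g(tP)}{1+P}\,r\ell\,dr,\qquad
\sum_{j\in\CJ}\frac{g(tP_j)}{1+P_j}\,r_j^2\ell(r_j),\qquad
\int_0^1H(tP)\,r\ell\,dr.
\end{equation}
The first controls the second, by \eqref{doubling} and monotonicity on $[r_{j+1},r_j]$. The difference $H(tP_j)-H(tP_{j-1})$ vanishes for $j\notin\CJ$, and by \eqref{doubling} it is at most $C_t\,g(tP_j)/(1+P_j)$. As $\sum_{i\geq j}r_i^2\ell(r_i)\le Cr_j^2\ell(r_j)$, the third quantity is finite if the second is. The lower bound for $H$ shows that the third controls the first.
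\medskip

\noindent{\it Step 3: a maximum principle for truncated potentials.} Let $m\in\M_+$ be carried either by a compact subset of $\Om$ or by $\bO$, and let $a>1$. We claim that there are $\delta,\lambda_0>0$ such that, for $\lambda\geq\lambda_0$, $y\in\Om$ and any nonempty compact $F\subset\supp m\setminus\{y\}$,
\begin{equation}\label{max}
P_m(z,\delta|y-z|)\le\lambda\ \ \forall z\in F\quad\Longrightarrow\quad\U[m\lfloor_F](y)\le a\lambda.
\end{equation}

\emph{Interior case.} For a positive measure $\nu$ and $r\geq0$ write
\[
N_r\nu(z)=\int\Gamma(\max\{|z-p|,r\})\,d\nu(p).
\]
Take $\nu=m\lfloor_F$ and $\ep>0$. By \eqref{Pgamma}, $N_r\nu(z)\le P_m(z,r)+C$ on $\supp m$. By \eqref{kernels} and \eqref{diag}, $\G[\nu]\le(1+\ep)N_0\nu+C_\ep$. These constants do not depend on $F$, and are absorbed by taking $\lambda_0$ large. So it is enough to find $\delta=\delta(N,\ep)\le1$ such that, for any finite positive $\nu$ carried by a compact set $F\not\ni y$,
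\[
N_{\delta|y-z|}\nu(z)\le\lambda\ \ \forall z\in F\quad\Longrightarrow\quad
N_0\nu(y)\le\begin{cases}\lambda+\nu(F),&N=2,\\(1+\ep)\lambda,&N\geq3.\end{cases}
\]
Let $z_0\in F$ be nearest to $y$. For $p\in F$ we have $\max\{|z_0-p|,\delta|y-z_0|\}\le2|y-p|$. This settles the case $N=2$, and gives $N_0\nu(y)\le2^{N-2}\lambda$ if $N\geq3$.

Suppose that the implication fails for $N\geq3$ along sequences $\nu_k$, $F_k$ and $\delta_k\to0$. By translation and scaling we may take $\lambda=1$, $y=0$ and $\dist(0,F_k)=1$. The measures $\Gamma(|p|)\,d\nu_k(p)$ have mass at most $2^{N-2}$. Along a subsequence they converge weakly on the compact space $\{|p|\geq1\}\cup\{\infty\}$. Write the limit as $\Gamma(|p|)\,d\nu(p)$ plus a mass $b$ at infinity. Then $N_0\nu(0)+b\geq1+\ep$.

Let $z_k\in F_k$ tend to $z\in\R^N$, and let $s>0$. For large $k$ we have $N_s\nu_k(z_k)\le1$. The functions $\Gamma(\max\{|z_k-p|,s\})/\Gamma(|p|)$ of $p$ converge uniformly and equal $1$ at infinity. Hence $N_s\nu(z)+b\le1$, and letting $s\to0$ gives $N_0\nu(z)+b\le1$. Every point of $\supp\nu$ is such a limit $z$, and so is, along a subsequence, some point of the unit sphere. Thus $b\le1$, and $N_0\nu\le1-b$ on $\supp\nu$. By the Maria--Frostman maximum principle \cite{La}, a bound for a Newtonian potential on the support of its measure holds in all of $\R^N$. So $N_0\nu(0)+b\le1$, a contradiction.

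\emph{Boundary case.} Let $w=\K[m\lfloor_F]$ and $c_0=r_0/(2\diam\Om)$. For $p\in\Om$ let $z_0\in F$ be nearest to $p$, and put $s=|p-z_0|$ and $p^*=z_0+c_0s\,\mathbf n_{z_0}$. For $z\in F$ we have $|p^*-z|\le3|p-z|$. So \eqref{kernels} gives
\begin{equation}\label{carleson}
w(p)\le C_1\Big(\frac{d(p)}{\dist(p,F)}\Big)^\alpha w(p^*),\qquad C_1=C_1(\Om,\kappa).
\end{equation}
We fix $\delta_0\in(0,1)$ with $C_1\delta_0^\alpha\le1$. Note that $p^*\in\CC_{z_0}$.

If $\kappa>0$, take $p=y$. Either $y\in\CC_{z_0}$, or $w(y)\le w(y^*)$ by \eqref{carleson}. In both cases $w(y)\le P_m(z_0,c_0s/2)$, and \eqref{max} holds with $\delta=c_0/2$.

If $\kappa=0$, suppose that \eqref{max} fails along sequences $\lambda_k$, $y_k$, $F_k$ and $\delta_k\to0$. Let $w_k=\K[m\lfloor_{F_k}]/\lambda_k$ and $s_k=\dist(y_k,F_k)$. By \eqref{carleson} and the hypothesis in \eqref{max},
\begin{equation}\label{wk}
w_k(p)\le C_1\,d(p)/\dist(p,F_k)\quad\text{whenever }c_0|p-z_0|>\delta_k|y_k-z_0|,
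\end{equation}
where $z_0\in F_k$ is nearest to $p$. Taking $p=y_k$ shows that $s_k/C_1\le d(y_k)\le s_k$ for large $k$.

Rescale by $p\mapsto(p-y_k)/s_k$ and pass to a subsequence. The domains converge, locally in $C^1$, to a domain $D\ni0$ which is a half-space or is homothetic to $\Om$. The sets $F_k$ converge in the sense of Kuratowski to a nonempty closed set $F_\infty\subset\partial D$. On each compact subset of $D$, the proviso in \eqref{wk} holds for large $k$. So the $w_k$ converge locally uniformly to a harmonic function $w_\infty$ with $w_\infty(0)\geq a$ and
\[
0\le w_\infty\le C_1\dist(\cdot,\partial D)/\dist(\cdot,F_\infty)\le C_1.
\]
This function tends to $0$ at the points of $\partial D\setminus F_\infty$. By the hypothesis in \eqref{max}, it is at most $1$ on an inner normal segment at each point of $F_\infty$. A bounded harmonic function in $D$ is the Poisson integral of its normal limits. Hence $w_\infty\le1$, a contradiction.
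\medskip

\noindent{\it Step 4: the level set estimate.} For $m$ and $a$ as in Step 3 and all large $\lambda$,
\begin{equation}\label{level}
\int_{\{\U[m]>a\lambda\}}\phi\,dy\le\frac C\lambda\int\!\!\int_0^1\one_{\{P_m(z,r)>\lambda\}}\,r\ell(r)\,dr\,dm(z),
\end{equation}
with $C$ independent of $\lambda$.

To see this, let $\rho(z)=\sup\{r>0:P_m(z,r)>\lambda\}$. For large $\lambda$ we have $\rho\le1$ on $\supp m$. Take $\delta$ from Step 3, with $\frac{1+a}2$ in place of $a$. By \eqref{max} and inner regularity, the set $\{z:\rho(z)<\delta|y-z|\}$ contributes at most $\frac{1+a}2\lambda$ to $\U[m](y)$. So, wherever $\U[m](y)>a\lambda$,
\[
\frac{a-1}2\,\lambda\le\int_{\{\delta|y-z|\le\rho(z)\}}U(y,z)\,dm(z).
\]
We multiply by $\phi(y)$ and integrate. For $z\in\supp m$ and $\rho\le1$, \eqref{kernels} gives
\[
\int_{\Om\cap B_{\rho/\delta}(z)}U(y,z)\phi(y)\,dy\le C\int_0^\rho r\ell(r)\,dr,
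\]
and \eqref{level} follows.
\medskip

\noindent{\it Step 5: sufficiency.} Let $\mu\in\M_+$ satisfy $\tau_\mu\geq1$ $\mu$-a.e., and let $0<t<1$. By \eqref{three}, the function $z\mapsto\int_0^1H(tP_\mu(z,r))\,r\ell\,dr$ is finite $\mu$-a.e. Choose compact sets $E_1\subset\Om$ and $E_2\subset\bO$ on which it is bounded, and such that $m_i=\mu\lfloor_{E_i}$ satisfy $\|\mu-m_1-m_2\|\le1-t$. We apply \eqref{level} with $a=1/t$ and $\lambda=s/t$, and integrate against $dg(s)$. Since $P_{m_i}\le P_\mu$, this gives
\[
\int_\Om g(t^2\U[m_i])\phi\,dy\le C+C\int\!\!\int_0^1H(tP_\mu(z,r))\,r\ell\,dr\,dm_i(z)<\infty.
\]
The function $\U[m_2]$ is bounded on a compact neighbourhood of $E_1$, and $\U[m_1]$ is bounded outside it. Hence
\[
t^3\,\U[m_1+m_2]\le\max\{t^2\U[m_1],\,t^2\U[m_2],\,C\}.
\]
So $\mu_t=t^3(m_1+m_2)$ satisfies $g(\U[\mu_t])\in L^1_\phi$, and $\mu_t\to\mu$ in $\M$ as $t\to1$.

If $\mu$ is signed, we apply this to $(\mu^+,g)$ and to $(\mu^-,\check g)$. By Step 1, the differences of the approximating measures are good, and so is their limit $\mu$.
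\medskip

\noindent{\it Step 6: necessity.} Let $u$ solve \eqref{P}. Since $-u$ solves the problem for $(-\mu,\check g)$, it suffices to treat $\mu^+$. Let $m$ be the restriction of $\mu^+$ either to $\Om$ or to $\bO$; on that set $P_m=P_{\mu^+}$. Put
\[
f=|g(u)|,\qquad\sigma=\mu^-+f\,dy,\qquad w=\U[m],\qquad\text{so that}\quad u\geq w-\U[\sigma].
\]
By Fubini's theorem,
\begin{equation}\label{fubini}
\int\Big(\int_\Om U(y,x)\frac{f(y)\phi(y)}{1+w(y)}\,dy\Big)dm(x)\le\int_\Om f\phi\,dy<\infty.
\end{equation}

Let $Z$ be the set of points $x$ at which $P_m(x,\cdot)$ is unbounded. Outside $Z$ we have $\tau_m=\infty$. The set $Z$ is Lebesgue negligible, because $m(B_s(x))=O(s^N)$ for Lebesgue-a.e.\ $x\in\Om$. So $m\lfloor_Z$ and $\hat\sigma$ are mutually singular. By the Besicovitch differentiation theorem, $\hat\sigma(B_s(x))=o(m(B_s(x)))$ for $m$-a.e.\ $x\in Z$. Fix such a point $x$ at which the inner integral in \eqref{fubini} is finite. Fix $0<t<1$, and use the notation of Step 2 for $P=P_m(x,\cdot)$. Thus $P_j\to\infty$.

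For large $j\in\CJ$ we construct sets $A_j\subset\Om\cap\{cr_j\le|y-x|\le Cr_j\}$ with $|A_j|\geq cr_j^N$ and
\begin{gather}
w\geq\tfrac{1+t}2P_j\quad\text{and}\quad U(\cdot,x)\phi\geq c\,r_j^{2-N}\ell(r_j)\quad\text{on }A_j,\label{A1}\\
\frac1{|A_j|}\int_{A_j}w\le CP_j,\qquad\frac1{|A_j|}\int_{A_j}\U[\sigma]=o(P_j).\label{A2}
\end{gather}
Here $c$ and $C$ do not depend on $j$.

If $x\in\Om$, take $A_j=\{\ep r_j/2<|y-x|<\ep r_j\}$. For $y\in A_j$ and every $z$ we have $|y-z|\le(1+\ep)\max\{|x-z|,r_j\}$. By \eqref{diag} and \eqref{Pgamma},
\[
w(y)\geq(1-\ep)(1+\ep)^{2-N}P_j-C_\ep.
\]
With $\ep$ small and fixed, this and \eqref{diag} give \eqref{A1}. The bounds \eqref{A2} follow from \eqref{meanint} and \eqref{small}.

If $x\in\bO$, the condition $j\in\CJ$ implies that $P_j$ is the supremum of $w$ over $\CC_x\cap\{r_j<|y-x|\le r_{j-1}\}$. Choose $y_j$ in this set with $w(y_j)\geq\frac{3+t}4P_j$, and take $A_j=B_{\ep d(y_j)}(y_j)$. As $w$ is positive and $\CL$-harmonic, $|\nabla w|\le Cw/d$. For a small fixed $\ep$ it follows that $\frac{1+t}2P_j\le w\le2P_j$ on $A_j$. The remaining assertions follow from \eqref{kernels}, \eqref{meanbd} and \eqref{small}.

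By \eqref{A2} and Chebyshev's inequality, for large $j\in\CJ$ we have $w\le4CP_j$ and $\U[\sigma]\le\frac{1-t}2P_j$ on at least half of $A_j$. There $u\geq tP_j$, and so $f\geq g(tP_j)$. The sets $A_j$ have bounded overlap. Hence, for some $j_0$,
\[
\sum_{j\in\CJ,\ j\geq j_0}\frac{g(tP_j)}{1+P_j}\,r_j^2\ell(r_j)\le C\int_\Om U(y,x)\frac{f\phi}{1+w}\,dy<\infty.
\]
By \eqref{three}, $\tau_m(x)\geq t$. Since $t<1$ is arbitrary, $\tau_m(x)\geq1$.\qed
\medskip

\noindent{\it Proof of Theorem 2.} By Theorem 1, the positive part of a good measure is good. So we need only consider measures $\theta\mu$ with $\theta$ Borel and $0\le\theta\le1$. Again by Theorem 1, we may suppose that $\mu$ is carried by $\Om$ or by $\bO$.

Let $x$ be a $\mu$-Lebesgue point of $\theta$ with $\theta(x)>0$. The measure $\sigma=|\theta-\theta(x)|\mu$ satisfies $\hat\sigma(B_s(x))=o(\mu(B_s(x)))$. By \eqref{small}, for every $\ep>0$,
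\[
|P_{\theta\mu}(x,r)-\theta(x)P_\mu(x,r)|\le P_\sigma(x,r)\le\ep P_\mu(x,r)+C_\ep.
\]
We use the third form of the test in \eqref{three}. Since $H$ is nondecreasing, and $H(s+C)\le H((1+\ep)s)+H(C+C/\ep)$, we obtain $\tau_{\theta\mu}(x)=\tau_\mu(x)/\theta(x)$. By Theorem 1, $\theta\mu$ is good if and only if $\theta\le\tau_\mu$ $\mu$-a.e. The largest such $\theta$ is $\min\{1,\tau_\mu\}$.\qed
\medskip

\noindent{\it Proof of Theorem 3.} Let $\Lambda$ be the upper limit in I, let $P=P_\mu(x,\cdot)$ and let $t>0$. If $t\Lambda<1$, then $g(tP(r))\le r^{\ep-2}$ for some $\ep>0$ and all small $r$. The integral in \eqref{test} then converges.

If $t\Lambda>1$, choose $t_1<t$ with $t_1\Lambda>1$. Along a sequence $s_k\to0$ we have
\[
H(tP(s_k))\geq\frac{g(tP(s_k))}{1+tP(s_k)}\geq e^{(t_1P(s_k))^\beta}\geq s_k^{-2}.
\]
By monotonicity $\int_0^{s_k}H(tP)\,r\ell\,dr\geq\frac12$ for all $k$, so the quantities in \eqref{three} are infinite. This proves I.

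For II, the function $\check g$ is bounded on $[0,\infty)$, so Theorem 1 puts no condition on $\mu^-$. We apply I to $\mu^+$ with $\beta=1$. Since $|S^{N-1}|=2\pi\omega_{N-2}$, we have $\Lambda=\Theta_{\mu^+}(x)/(4\pi)$ for $x\in\Om$. For $x\in\bO$, the value of $\Lambda$ is unchanged if the running supremum \eqref{Pbd} is replaced by $\K[\mu^+](x+r\mathbf n_x)$, because $\ln(1/r)$ increases to infinity as $r$ decreases to $0$. The assertions now follow from Theorems 1 and 2.\qed

\end{document}
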